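\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dn}[1]{[\![#1]\!]}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Stability of the radiation-dominated universe]{Global stability of the radiation-dominated universe for the Einstein--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially flat FLRW universe filled with a massless gas in thermal equilibrium is nonlinearly stable to the future, as a solution of the Einstein--Boltzmann system on $\R^3$. The cosmological constant is zero, and the perturbations are subject to no symmetry assumption and no spatial weight. The cross section is any scale-invariant one with bounded positive angular part. The perturbed spacetimes are future geodesically complete, the gas returns to equilibrium, and the gravitational waves scatter. The proof combines the hidden dissipation of the fluid moments with a spacetime bound for the gravitational waves which comes from dispersion.
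\end{abstract}
\maketitle

\section{Introduction}

A self-gravitating gas of massless particles is described by a Lorentzian metric $\tilde g$ and a density $f\ge0$ on its future null cones. They solve the Einstein--Boltzmann system
\begin{equation}\label{EB}
\operatorname{Ric}(\tilde g)=\frac1{8\pi}T[f],\qquad \mathcal X_{\tilde g}f=Q(f,f),
\end{equation}
where $\mathcal X_{\tilde g}$ is the geodesic spray. In an orthonormal frame a null momentum is $(p^a)=(|p|,p)$, the invariant measure is $d\varpi_p=dp/|p|$, and $T_{ab}=\int fp_ap_b\,d\varpi_p$. This tensor is trace free, so \eqref{EB} contains Einstein's equations with zero cosmological constant. The collision operator $Q=Q^+-Q^-$ is
\begin{equation}\label{Q}
\begin{aligned}
Q(f_1,f_2)(p)=\int& b(\cos\vartheta)\big[f_1(p')f_2(q')-f_1(p)f_2(q)\big]\\
&\times\delta^{(4)}(p+q-p'-q')\,d\varpi_q\,d\varpi_{p'}\,d\varpi_{q'}.
\end{aligned}
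\end{equation}
Here $\vartheta$ is the scattering angle in the center of momentum frame, and $b$ is bounded, measurable and positive almost everywhere. The cross section is proportional to $b$ divided by the squared collision energy, as it must be for an interaction with no length scale. Constant $b$ corresponds to massless $\varphi^4$ theory with classical statistics.

Let $\eta$ be the Minkowski metric, and from now on write $\tilde p$ for the momentum in a $\tilde g$-orthonormal frame. System \eqref{EB} has the Friedmann--Lema\^itre--Robertson--Walker (FLRW) solution
\begin{equation}\label{FLRW}
\tilde g=t^2\eta,\qquad f=J(p):=e^{-|p|},\qquad p=t\tilde p .
\end{equation}
This is the basic kinetic model of the radiation era. Its scale factor grows like the square root of proper time, so the expansion decelerates.

The Cauchy theory of the Einstein--Boltzmann system begins with the local existence theorem of Bancel--Choquet-Bruhat \cite{BCB}. Spatially homogeneous solutions were studied by Lee--Nungesser \cite{LN} and, for massless particles, by Lee--Nungesser--Tod \cite{LNT}. On a prescribed spacetime, equilibrium is known to be stable by work of Glassey--Strauss \cite{GS} for massive particles in Minkowski space. Strain--Taylor--Velozo Ruiz \cite{STV} treat massless hard balls on fixed FLRW backgrounds with toroidal slices.

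For coupled systems, most cosmological stability theorems rely on accelerated expansion. See Ringstr\"om \cite{Rin08,Rin13} for scalar fields and collisionless matter, and Rodnianski--Speck \cite{RS} for fluids. In the decelerated regime, Taylor \cite{Tay} proved that the metric in \eqref{FLRW} is stable for the collisionless system in spherical symmetry. Without symmetry, Bernhardt \cite{Ber} treated a nonlinear scalar field, and Bernhardt--Fajman--Wyatt \cite{BFW} treated polytropic fluids on $\mathbb T^3$. Linear waves on decelerated backgrounds were analyzed by Haghshenas \cite{Hag}. A perfect radiation fluid is unstable on these backgrounds, because arbitrarily small perturbations form shocks \cite{Spe,FOOW}. Marshall \cite{Mar} gives numerical evidence of instability for the coupled Einstein--Euler system.

This leaves the question whether the radiation era is stable when collisions and gravity are both taken into account. We show that it is. The closest results are \cite{Tay} and \cite{STV}, and we know of no earlier published global stability theorem for the Einstein--Boltzmann system without symmetry.

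Our strategy comes from the work of Cai--Lai--Zhang--Zhou \cite{CLZZ} on compressible flow with small viscosity. They recover the hidden Kawashima dissipation of the density, and control the coefficients in the energy estimate by a spacetime supremum norm obtained from wave propagation. In \eqref{FLRW} the ratio of the mean free path to the Hubble radius is of order $1/t$, so small viscosity arises by itself. The matter damps gravitational waves only at the integrable rate $t^{-2}$, and energy estimates alone leave a logarithmic divergence. We remove it with a spacetime norm of these waves. In \cite{CLZZ} such a norm comes from Morawetz and trace inequalities. Here a Strichartz inequality suffices, and no angular regularity in $x$ is needed.

Two more ingredients are specific to \eqref{EB}. The linear coupling between metric and matter has size $1/t$, and dissipation does not absorb it at low frequency. We treat it by a normal form inside the Hubble radius and by an explicit mode computation outside. Momentum derivatives are taken along Lorentz generators, which respect $Q$. The polynomial momentum weights and the separate treatment of the microscopic part follow Guo \cite{Guo03,Guo04}. The decreasing exponential weight follows Duan--Yang--Zhao \cite{DYZ}.

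Write $\nabla$ and $\partial^\alpha$ for derivatives in $x$, $\partial=(\partial_t,\nabla)$, and $\Box=\partial_t^2-\Delta$. Let $Z^I$ be a product of $|I|$ of the fields
\[
Z\in\{\,|p|\partial_{p^i},\ p^i\partial_{p^j}-p^j\partial_{p^i}\,\}.
\]
Momenta are expressed in the frame specified in Section 2.1. Data on $\{t=1\}$ consist of the induced metric $g_0$, the second fundamental form $K_0$ and the density $f_0$. For \eqref{FLRW} they are $(\mathrm{Id},\mathrm{Id},J)$.

\begin{thm}\label{main}
Let $N\ge8$. There are $\varepsilon_0,C>0$, depending only on $b$ and $N$, with the following property. Suppose that $(g_0,K_0,f_0)$ solves the Einstein constraint equations on $\R^3$, that $f_0\ge0$, and that
\[
\begin{aligned}
\varepsilon:={}&\|g_0-\mathrm{Id}\|_{H^{N+1}}+\|K_0-\mathrm{Id}\|_{H^N}\\
&+\sum_{|\alpha|+|I|\le N}\big\|e^{7|p|/8}\partial^\alpha Z^I(f_0-J)\big\|_{L^2_{x,p}}\le\varepsilon_0 .
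\end{aligned}
\]
Then \eqref{EB} has a classical solution $\tilde g=t^2(\eta+h)$, $f\ge0$, on $[1,\infty)\times\R^3$ with these data. It is future causally geodesically complete. For all $t\ge1$,
\begin{gather}
\|h\|_{L^2}+t\|\partial h\|_{H^N}+\sum_{|\alpha|+|I|\le N}\big\|e^{2|p|/3}\partial^\alpha Z^I(f-J)\big\|_{L^2_{x,p}}\le C\varepsilon,\label{bound}\\
\|h\|_{L^\infty}\le C\varepsilon t^{-1},\qquad
\big\|e^{|p|/2}(f-J)\big\|_{L^\infty_xL^2_p}\le C\varepsilon t^{-1/4}.\label{decay}
\end{gather}
As $t\to\infty$ we have $t\|\partial h\|_{L^\infty}\to0$, and $\|\nabla\partial(th-k_\infty)\|_{H^{N-2}}\to0$ for some solution of $\Box k_\infty=0$.
\end{thm}

\begin{rem}
Constant rescalings of the coordinates, $\tilde g$, $\tilde p$ and $f$ only multiply $b$ and the gravitational constant by positive numbers. The theorem therefore covers every temperature, chemical potential and initial time. We do not track the dependence of $\varepsilon_0$ on $b$, and we do not claim that the rate $t^{-1/4}$ is sharp.
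\end{rem}

\begin{rem}
Admissible data are plentiful. Take any small $(g_0-\mathrm{Id},K_0-\mathrm{Id})$ in $H^{N+2}\times H^{N+1}$. The constraints prescribe the energy and momentum densities. By the inverse function theorem these are attained by $f_0=\exp(\beta_a(x)p^a)$, with $\beta$ close to $(-1,0,0,0)$.
\end{rem}

The proof is a bootstrap for the unknowns
\[
\phi=f-J,\qquad k=th,\qquad W=(h,\partial k).
\]
With a large constant $\lambda$ to be chosen later, put
\[
\cA(t)=\|h\|_{L^\infty}+\|\partial h\|_{W^{N-3,\infty}},\qquad
\theta(t)=\frac34-\int_1^t\Big(\lambda\cA(s)+\frac1{32s^2}\Big)ds .
\]
Define the weights and the energy by
\begin{gather*}
m_{\alpha,I}=e^{\theta(t)|p|}\times
\begin{cases}(1+|p|)^{N-|I|+2},&|\alpha|+|I|\le5,\\ (1+|p|)^{N-|I|},&|\alpha|+|I|\ge6,\end{cases}\\
\cE(t)^2=\|W\|_{H^N}^2+\sum_{|\alpha|+|I|\le N}\|m_{\alpha,I}\partial^\alpha Z^I\phi\|_{L^2_{x,p}}^2 .
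\end{gather*}

\noindent\textbf{Bootstrap assumptions.} For a small $\delta\le1/(32\lambda)$ we assume
\begin{equation*}
\sup_{[1,T]}\cE\le\delta,\tag{BA1}
\end{equation*}
\begin{equation*}
\int_1^T\cA\,dt\le\delta.\tag{BA2}
\end{equation*}

\begin{rem}
(BA2) gives $\theta\in[\frac{11}{16},\frac34]$. All implicit constants below are uniform for $\theta\in[\frac58,\frac34]$ and do not depend on $\lambda$, $\delta$ or $T$.
\end{rem}

We shall show that $\delta$ can be replaced by $C\varepsilon$ in both assumptions.

\section{Preliminaries}

\subsection{Conformal symmetry and the reduced equations}

Let $g=t^{-2}\tilde g=\eta+h$, with lapse $n=(-g^{00})^{-1/2}$ and spatial part $\bar g=(g_{ij})$. Let $e_0$ be the future $g$-unit normal to the slices, and set $e_i=\sum_j(\bar g^{-1/2})_{ij}\partial_j$. For $\tilde g$ we use the frame $t^{-1}e_a$. A covector with components $\tilde p$ in this frame has components $p=t\tilde p$ in the frame $e_a$.

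The two geodesic Hamiltonians differ by the factor $t^{-2}$, so $\mathcal X_{\tilde g}=t^{-2}\mathcal X_g$ on null covectors. The substitution $\tilde p=p/t$ produces the same factor in \eqref{Q}. Hence $\mathcal X_gf=Q(f,f)$ and $T_{\mu\nu}=t^{-2}\int fp_\mu p_\nu\,d\varpi_p$.

The connection coefficients of an orthonormal frame lie in the Lorentz algebra. With $\omega=p/|p|$, the Boltzmann equation therefore becomes
\begin{equation}\label{Bol}
\cT f=n|p|^{-1}Q(f,f),\qquad \cT=\partial_t+v\cdot\nabla+\gamma\cdot Z .
\end{equation}
Both $v-\omega$ and $\gamma$ are polynomials in $\omega$. The coefficients of $v-\omega$ are smooth functions of $h$ vanishing at $0$, and those of $\gamma$ have the form $c(h)\partial h$. The fields $Z$ preserve polynomials in $\omega$, span a Lie algebra, and have bounded divergence. Lorentz invariance gives
\begin{equation}\label{Leib}
ZQ^\pm(f_1,f_2)=Q^\pm(Zf_1,f_2)+Q^\pm(f_1,Zf_2).
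\end{equation}
If $K$ is the second fundamental form of the slices for $g$, then
\[
\cT|p|=-|p|\big(nK(e_i,e_j)\omega^i\omega^j+\omega^ie_in\big).
\]
So the part of $-\cT J$ that is linear in $h$ is
\begin{equation}\label{S}
S=\tfrac12|p|J\big(\omega^i\partial_ih_{00}-\omega^i\omega^j(\partial_th_{ij}-2\partial_ih_{0j})\big).
\end{equation}

Let $\Gamma^\sigma_{\mu\nu}$ be the Christoffel symbols of $g$, set $\Gamma^\sigma=g^{\mu\nu}\Gamma^\sigma_{\mu\nu}$, and move indices with $g$. Then
\begin{gather*}
\operatorname{Ric}(\tilde g)_{\mu\nu}=\operatorname{Ric}(g)_{\mu\nu}+t^{-1}(2\Gamma^0_{\mu\nu}+\Gamma^0g_{\mu\nu})+t^{-2}(4\delta^0_\mu\delta^0_\nu-g^{00}g_{\mu\nu}),\\
\operatorname{Ric}(g)_{\mu\nu}=-\tfrac12g^{\sigma\rho}\partial_\sigma\partial_\rho h_{\mu\nu}+\partial_{(\mu}\Gamma_{\nu)}+c(h)(\partial h,\partial h).
\end{gather*}
We use the generalized wave gauge
\[
\cC_\mu:=\Gamma_\mu-2t^{-1}h_{0\mu}=0,
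\]
whose linearization appears in \cite{ITTW}. The reduced Einstein equations are
\begin{equation}\label{red}
\operatorname{Ric}(\tilde g)_{\mu\nu}-\partial_{(\mu}\cC_{\nu)}-t^{-1}\cC^0g_{\mu\nu}=\tfrac1{8\pi}T_{\mu\nu}.
\end{equation}
The linear part of the left side is
\[
\tfrac12\Box h_{\mu\nu}+t^{-1}\partial_th_{\mu\nu}+t^{-2}\big(h_{\mu\nu}-h_{00}\eta_{\mu\nu}-\delta^0_\mu h_{0\nu}-\delta^0_\nu h_{0\mu}\big).
\]
Since $\int|p|J\,dp=24\pi$, the contribution of $J$ to the right side is $t^{-2}(4n^2\delta^0_\mu\delta^0_\nu+g_{\mu\nu})$. Here $n^2=1-h_{00}+O(h^2)$. Define
\begin{gather*}
\tau_{ab}=\frac1{8\pi}\int\phi\,p_ap_b\,d\varpi_p,\\
(\cM h)_{00}=-6h_{00},\qquad(\cM h)_{0i}=2h_{0i},\qquad(\cM h)_{ij}=2h_{00}\delta_{ij}.
\end{gather*}
After multiplication by $2tn^2$, equation \eqref{red} reads
\begin{equation}\label{wave}
(\partial_t^2-2n^2g^{0j}\partial_j\partial_t-n^2g^{ij}\partial_i\partial_j)k
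=t^{-1}\big(\cM h+2\tau+R_1(W)+R_2(h)\tau\big),
\end{equation}
with smooth functions $R_1=O(|W|^2)$ and $R_2=O(|h|)$.

At $t=1$ we set $h_{0\mu}=0$, $\bar g=g_0$ and $\partial_t\bar g=2(K_0-g_0)$. We then solve $\Gamma_\mu=0$ for $\partial_th_{0\mu}$. This gives $\cE(1)\lesssim\varepsilon$.

\begin{lem}\label{gauge}
A solution of \eqref{Bol}, \eqref{wave} with these data satisfies $\cC=0$, and so solves \eqref{EB}.
\end{lem}

\begin{proof}
This is the usual argument, as in \cite{Rin08}. Collisions conserve four-momentum, so $T$ is divergence free. By \eqref{red} and the Bianchi identity, $\cC$ solves a linear homogeneous system with principal part $\Box_{\tilde g}$. At $t=1$ we have $\cC=0$. There the $0\mu$ components of the trace reversal of $\operatorname{Ric}(\tilde g)-T/8\pi$ equal $\frac12\partial_t\cC_\mu$, and they vanish by the constraints. Uniqueness gives $\cC=0$.
\end{proof}

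In the center of momentum frame, $\delta^{(4)}d\varpi_{p'}d\varpi_{q'}$ is half the surface measure of $\mathbb S^2$. Thus
\[
Q^-(f_1,f_2)=\bar bf_1\int f_2\,d\varpi,\qquad \bar b=\frac12\int_{\mathbb S^2}b .
\]
The linearized collision operator is
\[
\cL\phi=-Q(\phi,J)-Q(J,\phi)=\nu_0\phi-\cK\phi,\qquad \nu_0=4\pi\bar b .
\]
Separating the linear terms, we write the system as
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\Box k=t^{-1}(\cM h+2\tau)+G_0,\\
&\partial_t\phi+\omega\cdot\nabla\phi+|p|^{-1}\cL\phi=S+G_1+|p|^{-1}G_2 .
\end{aligned}\right.
\end{equation}
Here $G_0$ is read off from \eqref{wave}, and
\begin{align*}
G_1&=-(v-\omega)\cdot\nabla\phi-\gamma\cdot Z\phi-(\cT J+S),\\
G_2&=Q(\phi,\phi)+(n-1)\big(Q(\phi,\phi)-\cL\phi\big).
\end{align*}
The gauge condition becomes
\begin{equation}\label{glin}
\begin{aligned}
\partial_th_{00}+\partial_th_{jj}+4t^{-1}h_{00}-2\partial_jh_{0j}&=(G_3)_0,\\
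\partial_th_{0i}+2t^{-1}h_{0i}-\partial_jh_{ij}+\tfrac12\partial_i(h_{jj}-h_{00})&=(G_3)_i,
\end{aligned}
\end{equation}
with $G_3=O(|h||\partial h|)$.

\subsection{Basic inequalities}

Call a weight $m=(1+|p|)^we^{\theta|p|}$ admissible if $0\le w\le N+2$ and $\frac12\le\theta\le\frac34$. Set
\[
|F|_m^2=\int m^2|F|^2dp,\qquad [F]_m^2=\int m^2|F|^2\frac{dp}{|p|}.
\]
The $L^2_x$ norms of these quantities are $\|F\|_m$ and $\dn{F}_m$. The subscript $J$ stands for $m=J^{-1/2}$.

Let $\cN=\operatorname{span}\{J,p^aJ\}$. Let $PF$ be the element of $\cN$ with the same five moments $\int(1,p^a)F\,dp$ as $F$, and put $F^\perp=F-PF$. The projection $P$ is orthogonal for $|\cdot|_J$. By Cauchy--Schwarz,
\begin{equation}\label{P}
\begin{aligned}
|Z^IPF|&\lesssim(1+|p|)^{|I|+1}J\,\|(1+|p|)F\|_{L^1_p},\\
\|(1+|p|)F\|_{L^1_p}&\lesssim\min\big\{|F|_J,\ [F]_J,\ \big||p|^{1/2}F\big|_J\big\}.
\end{aligned}
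\end{equation}
The conservation laws say that $P(|p|^{-1}\cL\phi)=P(|p|^{-1}G_2)=0$.

\medskip\noindent\textbf{(1) Sobolev and Strichartz inequalities.}
For functions on $\R^3$ with values in a Hilbert space, and integers $0\le s\le N$, we use
\begin{equation}\label{sob}
\begin{gathered}
\|u\|_{L^6}\lesssim\|\nabla u\|_{L^2},\qquad \|u\|_{L^\infty}\lesssim\|\nabla u\|_{H^1},\\
\|cu\|_{H^s}\lesssim\big(\|c\|_{L^\infty}+\|\nabla c\|_{H^{N-1}}\big)\|u\|_{H^s}.
\end{gathered}
\end{equation}
Since $k=th$, we have
\begin{equation}\label{h}
\|h\|_{L^\infty}+\|\partial h\|_{H^N}\lesssim t^{-1}\cE,\qquad \|W\|_{W^{1,\infty}}\lesssim t\cA .
\end{equation}

\begin{lem}[\cite{KT}]\label{str}
On any interval $[t_0,t_1]$, with a constant independent of the interval,
\[
\|U\|_{L^4_tL^{12}_x}\lesssim\|\nabla U(t_0)\|_{L^2}+\|\nabla(\partial_t-i|\nabla|)U\|_{L^1_tL^2_x}.
\]
\end{lem}

\noindent\textbf{(2) Bilinear estimates.}

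\begin{lem}\label{bil}
For admissible $m$,
\[
[Q^\pm(F_1,F_2)]_m\lesssim\min\big\{[F_1]_m[F_2]_m,\ |F_1|_m[F_2]_m+[F_1]_m|F_2|_m\big\}.
\]
Moreover $[Q^-(F_1,F_2)]_m\lesssim[F_1]_m|F_2|_m$.
\end{lem}

\begin{proof}
For $Q^-$ use $\int|F_2|\,d\varpi\lesssim\min\{|F_2|_m,[F_2]_m\}$. For $Q^+$, let $d\Sigma$ be $\delta^{(4)}$ times the four measures $d\varpi$. On its support $E:=|p|+|q|=|p'|+|q'|$, so $m(p)\le m(p')m(q')e^{-|q|/2}$. For $\sigma\in\{0,1\}$, Cauchy--Schwarz bounds $|\int mQ^+(F_1,F_2)H\,d\varpi|^2$ by a constant times
\[
\int E^\sigma|mF_1|^2(p')\,|mF_2|^2(q')\,d\Sigma\ \cdot\int|q|^{-\sigma}e^{-|q|}|H(p)|^2\,d\Sigma .
\]
In each factor, integration in the two unused momenta gives $2\pi$. The second factor is therefore $\lesssim\int|H|^2d\varpi$. By duality, the two values of $\sigma$ give the two bounds.
\end{proof}

\noindent\textbf{(3) The linearized operator.}
For constant $b$ the spectrum of $\cL$ was computed by Denicol--Noronha \cite{DN}. We need only the following facts.

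\begin{lem}\label{gap}
For admissible $m$, $|I|\le N$ and $\kappa>0$,
\begin{equation}\label{K}
[\cK Z^IF]_m\le\kappa[Z^IF]_m+C_\kappa\|F\|_{L^1_p}.
\end{equation}
There is also $c>0$ such that
\begin{equation}\label{coer}
\int J^{-1}\overline F\,\cL F\,d\varpi\ge c\,[F^\perp]_J^2 .
\end{equation}
\end{lem}

\begin{proof}
Use the coordinates $r=|q|$ and $r'=|q+p-p'|$, in which $dq=2\pi rr'|p-p'|^{-1}dr\,dr'$. They give
\begin{equation}\label{yuk}
\int J(q')\delta^{(4)}(p+q-p'-q')\,d\varpi_qd\varpi_{q'}=\frac{2\pi}{|p-p'|}e^{-(|p-p'|+|p|-|p'|)/2}.
\end{equation}
Conjugate $\cK$ by $F\mapsto|p|^{-1/2}mF$. By \eqref{yuk} and the formula for $Q^-$, the resulting operator on $L^2(dp)$ has a kernel bounded by
\[
C|p|^{-1/2}\,\frac{e^{-|p-p'|/8}}{|p-p'|}\,|p'|^{-1/2}.
\]
The middle factor is a multiple of the kernel of $(\frac1{64}-\Delta)^{-1}$. By Hardy's inequality, the region $\max(|p|,|p'|)>R$ contributes an operator of norm $O(R^{-1/2})$.

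On the remaining region the kernel is square integrable, and all admissible weights are comparable. There we approximate the kernel of $\cK$ in Hilbert--Schmidt norm by finite sums $\sum\chi_i(p)\tilde\chi_i(p')$, with $\chi_i,\tilde\chi_i\in C_c^\infty(\{0<|p|<R\})$. Moving $Z^I$ onto $\tilde\chi_i$ proves \eqref{K}. It also follows that $\cK$ is compact for $[\cdot]_J$.

With $\chi=F/J$, the left side of \eqref{coer} equals
\[
\frac14\int bJ(p)J(q)\,|\chi(p')+\chi(q')-\chi(p)-\chi(q)|^2d\Sigma .
\]
So $\cL$ is self-adjoint and nonnegative. Its kernel contains $\cN$ and does not depend on $b$. Take $b=1$, so that $\nu_0=8\pi^2$, and suppose that $\cL F=0$ and $\int F\,d\varpi=0$. By \eqref{yuk}, $H=J^{-1/2}F$ satisfies $H=2(\frac14-\Delta)^{-1}(H/|p|)$. Hence $H\in H^1$ and
\[
\big(-\Delta-2|p|^{-1}\big)H=-\tfrac14H .
\]
This is the second level of the hydrogen atom, which has multiplicity four \cite[Chapter 10]{Tes}. Therefore $\ker\cL=\cN$. Compactness of $\cK$ gives a spectral gap. Since $1-P$ is bounded for $[\cdot]_J$ and vanishes on $\cN$, we obtain \eqref{coer}.
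\end{proof}

\noindent\textbf{(4) Estimates for the nonlinear terms.}
Put $\phi_0=\phi^\perp$, and $\phi_\alpha=\partial^\alpha\phi$ for $\alpha\ne0$. With sums over $|\alpha|+|I|\le N$, define
\[
\cD^2=\sum\dn{Z^I\phi_\alpha}_{m_{\alpha,I}}^2,\qquad
\cB^2=\sum\big\||p|^{1/2}Z^I\phi_\alpha\big\|_{m_{\alpha,I}}^2 .
\]
Let $\cD_{<l}$ be the part of $\cD$ with $|I|<l$, and set $\cD_J^2=\sum_{|\alpha|\le N}\dn{\phi_\alpha}_J^2$.

Until the end of Section 4.1 we consider a solution on $[1,T]$ with $\cC=0$ that satisfies (BA1), (BA2) and $\cD,\cB\in L^2(1,T)$. In this class the energy identities are justified by Friedrichs' commutator lemma and cutoffs in $\log|p|$.

\begin{lem}\label{non}
For $|\alpha|+|I|\le N$ and $m=m_{\alpha,I}$,
\begin{gather}
\|G_0\|_{H^{N-1}}+\|G_1\|_J+\|G_3\|_{L^2}\lesssim(\cA+t^{-2})\cE,\label{n1}\\
\sum_{|\alpha'|\le N-1}\big\||p|^{1/2}\partial^{\alpha'}(S+G_1)\big\|_J\lesssim t^{-1}\cE,\label{n2}\\
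\dn{\partial^\alpha Z^IQ(\phi,\phi)}_m+t\,\dn{\partial^\alpha Z^I(G_2-Q(\phi,\phi))}_m\lesssim\cE\cD.\label{n3}
\end{gather}
\end{lem}

\begin{proof}
Moser's inequalities, \eqref{sob} and \eqref{h} give
\begin{equation}\label{R}
t^{-1}\|R_1(W)+R_2(h)\tau\|_{H^N}\lesssim\cA\cE+t^{-2}\cE^2 .
\end{equation}
The quasilinear part of $G_0$ is bounded in $H^{N-1}$ by
\[
C\|h\|_{L^\infty}\|\partial k\|_{H^N}+C\|\nabla h\|_{H^{N-1}}\|\nabla\partial k\|_{L^\infty}\lesssim\cA\cE .
\]
The rest of \eqref{n1}, and \eqref{n2}, follow from the form of $v$ and $\gamma$ together with \eqref{sob} and \eqref{h}. Powers of $|p|$ cause no loss here, because $\theta\ge\frac58$.

By \eqref{Leib} and Lemma \ref{bil}, the first term in \eqref{n3} is bounded by $L^2_x$ norms of products $|X_1|_m[X_2]_m$. Here $X_i=\partial^{\alpha_i}Z^{I_i}\phi$, and the two factors share the derivatives. The factor of lower order can take two more $x$-derivatives and still have order at most $N$ and weight at least $m$.

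If that factor is $X_2$, then $\sup_x[X_2]_m\lesssim\cD$ by \eqref{sob}. If it is $X_1$, then $|X_1|_m$ is $O(\cE)$ in $L^3_x\cap L^\infty_x$. In this case $X_2$ equals $Z^{I_2}\phi_{\alpha_2}$, plus $Z^{I_2}P\phi$ when $\alpha_2=0$. These two terms are $O(\cD)$ in $L^2_x$ and $L^6_x$ respectively.

Finally $\partial^\alpha\cL\phi=\cL\phi_\alpha$, so the first bound in Lemma \ref{bil} gives $\dn{\partial^\alpha Z^I\cL\phi}_m\lesssim\cD$. By \eqref{sob} and \eqref{h}, multiplication by $n-1$ gains the factor $t^{-1}\cE$.
\end{proof}

\section{Energy Estimates}

All errors will be bounded by the nondecreasing function
\[
\cR(t)=\cE(1)^2+\int_1^t\big((\cA+s^{-2})\cE^2+s^{-1}\cE\cD+\cE\cD^2\big)ds .
\]

\subsection{The lowest-order estimate}

The dissipation does not control $P\phi$ in $L^2_x$. At this order we therefore need the precise form of the linear coupling.

\begin{lem}\label{low}
For $t\le T$,
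\[
\|W(t)\|_{L^2}^2+\|\phi(t)\|_J^2+\int_1^t\dn{\phi^\perp}_J^2\,ds\lesssim\cR(t).
\]
\end{lem}

\begin{proof}
Take the Fourier transform in $x$ and fix $\xi\ne0$. Write
\[
z=t|\xi|,\qquad\psi=P\hat\phi,\qquad d=[\hat\phi^\perp]_J,\qquad \mathsf g=|\hat G_0|+|\hat G_1|_J+|\hat G_3|.
\]
Let $z_0$ be a large constant. In each of the regions $z\ge z_0$ and $z\le z_0$ we construct a functional $\mathsf e\sim|\hat W|^2+|\hat\phi|_J^2$ such that
\begin{equation}\label{lyap}
\mathsf e'+cd^2\le C\big(t^{-2}+t^{-1}\min\{z,z^{-1}\}\big)\mathsf e+C\mathsf g\sqrt{\mathsf e}+C[\hat G_2]_J^2 .
\end{equation}

\medskip\noindent\textbf{Case 1: $z\ge z_0$.}
Let $\sigma=\xi/|\xi|$, and let $A=P(\omega\cdot\sigma)$ act on $\cN$. This operator is self-adjoint. Its norm is independent of $\sigma$ and is less than $1$, because $|\omega\cdot\sigma|<1$ almost everywhere and $\dim\cN<\infty$.

For $U_\pm=(\partial_t\pm i|\xi|)\hat k$ we have $|\hat h|\lesssim|U|/z$, and \eqref{lin} gives
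\begin{equation}\label{osc}
\begin{aligned}
\partial_tU_\pm\mp i|\xi|U_\pm&=t^{-1}(\cM\hat h+2\hat\tau)+\hat G_0,\\
\partial_t\psi+i|\xi|A\psi&=O(|\xi|d+t^{-1}|U|+\mathsf g).
\end{aligned}
\end{equation}
Let $\mathsf e_1=|U_+|^2+|U_-|^2+|\hat\phi|_J^2$. The quantity $t\hat S$ is linear in $(U,\hat h)$, and $\hat\tau$ is linear in $\psi$ up to $O(d)$. By \eqref{coer}, there are bounded matrices $B_\pm(\sigma)$ such that
\[
\mathsf e_1'+2cd^2\le\frac1t\sum_\pm\re\langle B_\pm U_\pm,\psi\rangle
+C\Big(\frac{d\sqrt{\mathsf e_1}}t+\frac{\mathsf e_1}{tz}+\mathsf g\sqrt{\mathsf e_1}+d[\hat G_2]_J\Big).
\]
Inner products are linear in the first argument. Since $A\pm1$ is invertible, we may set
\[
\mathsf e=\mathsf e_1-\frac1z\sum_\pm\re\big\langle(i(A\pm1))^{-1}B_\pm U_\pm,\psi\big\rangle .
\]
Fix $z_0$ so that $\mathsf e\sim\mathsf e_1$. By \eqref{osc}, the derivative of the correction cancels the term containing $B_\pm$. The remaining errors are $O(t^{-1}d\sqrt{\mathsf e_1}+(tz)^{-1}\mathsf e_1+\mathsf g\sqrt{\mathsf e_1})$. Young's inequality gives \eqref{lyap}.

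\medskip\noindent\textbf{Case 2: $z\le z_0$.}
Put $D=t\partial_t$ and $Y=(\hat h,D\hat h,\psi)$. Write $a=\hat h_{00}$, $y_i=\hat h_{0i}$ and $u=D\hat h_{jj}$, and let $\chi$ be the trace-free part of $\hat h_{ij}$. As coordinates for $\psi$ we take
\[
\rho=\hat\tau_{00},\qquad j_i=\hat\tau_{0i},\qquad\varrho=\frac1{8\pi}\int\hat\phi\,dp .
\]
Then $\hat\tau_{ij}=\frac13\rho\,\delta_{ij}+O(d)$. Let $\equiv$ denote equality up to $O(z|Y|+d+t\mathsf g)$. From \eqref{S}, \eqref{lin} and $\int|p|^2J\,dp=96\pi$ we get
\begin{gather*}
(D^2+D+6)a\equiv2\rho,\qquad(D+1)u\equiv6a+2\rho,\qquad D\rho\equiv-2u,\\
(D^2+D-2)y\equiv2j,\qquad Dj\equiv0,\qquad(D^2+D)\chi\equiv0,\qquad D\varrho\equiv-\tfrac12u .
\end{gather*}
This system has growing modes, but they violate the gauge condition. Indeed, \eqref{glin} gives $(D+4)a+u\equiv0$ and $(D+2)y\equiv0$. Adding twice these relations, we replace the equations for $u$ and $y$ by
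\[
(D+3)u+2(D+1)a\equiv2\rho,\qquad(D+1)(D+2)y\equiv2j .
\]

The result is a system $DY\equiv B_0Y$ with a constant matrix $B_0$. The block $(a,Da,u,\rho)$ has characteristic polynomial
\[
(r^2+r+6)(r^2+3r+4)-8(r+1)=(r^2+3r+8)(r^2+r+2),
\]
whose roots have negative real part. For solutions of $DY=B_0Y$, this block decays exponentially in $\log t$. The other equations then show that $\hat h_{jj},\varrho,j,y,Dy,\chi,D\chi$ stay bounded.

Thus $e^{sB_0}$ is bounded for $s\ge0$. By the Jordan form there is a positive definite $\Theta$ with $\re\langle\Theta B_0Y,Y\rangle\le0$. Next, pair the second equation of \eqref{lin} with $\hat\phi^\perp$. Since $|\xi|\le z_0/t$,
\[
\partial_t|\hat\phi^\perp|_J^2+2cd^2\lesssim t^{-1}|Y|d+\mathsf g|\hat\phi^\perp|_J+d[\hat G_2]_J .
\]
Hence $\mathsf e=\langle\Theta Y,Y\rangle+|\hat\phi^\perp|_J^2$ satisfies \eqref{lyap}.

\medskip
The coefficient of $\mathsf e$ in \eqref{lyap} has a time integral bounded independently of $\xi$, and each frequency changes region at most once. Therefore
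\[
\sup_{[1,t]}\mathsf e+\int_1^td^2\lesssim\mathsf e(1)+\Big(\int_1^t\mathsf g\Big)^2+\int_1^t[\hat G_2]_J^2 .
\]
Integrate in $\xi$, and apply Minkowski's inequality and Lemma \ref{non}. The proof ends with the bound $\big(\int_1^t(\cA+s^{-2})\cE\,ds\big)^2\le2\cR(t)$.
\end{proof}

\subsection{Energy estimates for derivatives}

\begin{lem}\label{comm}
Let $l=|I|$, $|\alpha|+l\le N$, $X=Z^I\phi_\alpha$ and $m=m_{\alpha,I}$. Then
\begin{equation}\label{c1}
\begin{aligned}
\frac12\frac d{dt}\|X\|_m^2&+|\theta'|\big\||p|^{1/2}X\big\|_m^2+\iint m^2X\cL X\,d\varpi\,dx\\
&\le C(\cD_J+\cD_{<l})\dn X_m+C\cA\cB^2+C\cR'.
\end{aligned}
\end{equation}
For $1\le|\alpha|\le N$ we also have
\begin{equation}\label{c2}
\frac d{dt}\|\partial^\alpha\phi\|_J^2+c\,\dn{\partial^\alpha\phi^\perp}_J^2\le C\cR'.
\end{equation}
\end{lem}

\begin{proof}
First let $\alpha\ne0$. Apply $\partial^\alpha Z^I$ to
\begin{equation}\label{T}
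\cT\phi+|p|^{-1}\cL\phi=-\cT J+|p|^{-1}G_2
\end{equation}
and pair with $m^2X$.

\medskip\noindent\textbf{Transport and source terms.}
The divergence of $\cT$ is $O(\cA)$, and $|Zm|\lesssim(1+|p|)m$. So $\cT X$ gives the first two terms of \eqref{c1}, with an error $O(\cA(\cE^2+\cB^2))$. The term $\cT J$ contributes $O(t^{-1}\cE\cD)$, by \eqref{h} and $\theta\le\frac34$. The term $G_2$ contributes $O(\cE\cD^2)$, by \eqref{n3}.

\medskip\noindent\textbf{The collision commutator.}
By \eqref{Leib}, $[Z^I,|p|^{-1}\cL]\phi_\alpha$ is a sum of terms $O(|p|^{-1})Q(Z^{I_1}J,Z^{I_2}\phi_\alpha)$ with $|I_2|<l$, and of terms with the two arguments exchanged. By Lemma \ref{bil} it contributes $O(\cD_{<l}\dn X_m)$.

\medskip\noindent\textbf{The transport commutator.}
Up to polynomials in $\omega$, $[\partial^\alpha Z^I,\cT]\phi$ is a sum of terms $cX'$. Here $X'=\partial^{\alpha'}Z^{I'}\phi$, and $c$ is an $x$-derivative of order $j\le|\alpha|$ of a coefficient of $v$ or $\gamma$. The indices satisfy
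\[
|I'|\le l+1,\qquad|\alpha'|+|I'|\le|\alpha|+l-\max\{0,j-1\}.
\]
There are three cases.

(i) Suppose $j=0$ and $c$ comes from $v$. Then $|I'|<l$, $\alpha'\ne0$ and $(1+|p|)m\le m_{\alpha',I'}$. The contribution is $O(\cD_{<l}\dn X_m)$.

(ii) For all other terms with $j\le N-3$ we have $|c|\lesssim\cA$ and $m\le(1+|p|)m_{\alpha',I'}$. The contribution is $O(\cA(\cE^2+\cB^2))$. When $\alpha'=0$ we use \eqref{P} for the part $P\phi$.

(iii) Suppose $j\ge N-2$. Then $|\alpha|+l\ge6$ and $|\alpha'|+|I'|+2\le5$. The two extra powers in the low-order weights give $\sup_x|(1+|p|)X'|_m\lesssim\cE$. Since $\|c\|_{L^2}\lesssim t^{-1}\cE$, the contribution is $O(t^{-1}\cE^2\cD)$.

\medskip
This proves \eqref{c1} for $\alpha\ne0$. For $\alpha=0$, note that $\phi^\perp$ solves \eqref{T} with the additional source $-\cT P\phi$, and that
\[
\partial_tP\phi=-P\big(v\cdot\nabla\phi+\gamma\cdot Z(J+\phi)\big).
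\]
By \eqref{P} this source contributes $O((\cD_J+t^{-1}\cE)\dn X_m)$. In case (i) we write $\nabla\phi^\perp=\nabla\phi-P\nabla\phi$, which adds $O(\cD_J\dn X_m)$. The other terms are estimated as before.

For \eqref{c2}, repeat the computation with $l=0$ and $m=J^{-1/2}$, and use \eqref{coer}. The collision commutator and case (i) do not occur. The terms previously bounded by $\cB$ are now bounded by $\cE$, since $\theta\ge\frac58$.
\end{proof}

\begin{lem}\label{unw}
For $t\le T$,
\[
\|W(t)\|_{H^N}^2+\sum_{|\alpha|\le N}\Big(\|\partial^\alpha\phi(t)\|_J^2+\int_1^t\dn{\partial^\alpha\phi^\perp}_J^2\,ds\Big)\lesssim\cR(t).
\]
\end{lem}

\begin{proof}
In view of Lemma \ref{low} and \eqref{c2}, it remains to estimate $\partial\partial^\alpha k$ for $1\le|\alpha|\le N$. Apply $\partial^\alpha$ to \eqref{wave}. The commutator has $L^2$ norm at most
\[
C\|\nabla h\|_{L^\infty}\|\partial k\|_{H^N}+C\|\nabla h\|_{H^{N-1}}\|\nabla\partial k\|_{L^\infty}\lesssim\cA\cE .
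\]
Because $\alpha\ne0$, we have $\|\partial^\alpha h\|_{L^2}\lesssim t^{-1}\cE$ and $\|\partial^\alpha\tau\|_{L^2}\lesssim\cD$. Multiply by $\partial_t\partial^\alpha k$ and use \eqref{R} to get
\[
\frac d{dt}\int\big(|\partial_t\partial^\alpha k|^2+n^2g^{ij}\partial_i\partial^\alpha k\cdot\partial_j\partial^\alpha k\big)dx\lesssim(\cA+t^{-2})\cE^2+t^{-1}\cE\cD .
\]
Integration in time completes the proof.
\end{proof}

\subsection{Hidden dissipation for the fluid moments}

We use a compensating function in the sense of Kawashima \cite{Kaw}. The direction $|p|J$ plays the role that the density plays in \cite{CLZZ}.

\begin{lem}\label{hid}
For $t\le T$ we have $\int_1^t\cD_J^2\,ds\lesssim\cR(t)$.
\end{lem}

\begin{proof}
Keep the notation $\sigma,A,\psi$ from Lemma \ref{low}, and let $E=(1-P)(\omega\cdot\sigma)$ act on $\cN$. Suppose that $E$ annihilates $(c_0+c_1\cdot p+c_2|p|)J$. Comparing homogeneity and parity, we see that $c_0\,\omega\cdot\sigma$ and $(\omega\cdot\sigma)(c_1\cdot\omega)$ are constant on $\mathbb S^2$. Hence $c_0=0$ and $c_1=0$.

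So $\ker E$ is spanned by $|p|J$, while $A(|p|J)=(\sigma\cdot p)J$ does not lie in $\ker E$. It follows that, uniformly in $\sigma$,
\begin{equation}\label{SK}
|E\psi|_J^2+|EA\psi|_J^2\gtrsim|\psi|_J^2 .
\end{equation}

Write $\partial_t\phi+\omega\cdot\nabla\phi=G$, and set
\[
\zeta=P\big((\omega\cdot\sigma)\hat\phi^\perp\big),\qquad r=|\xi|[\hat\phi^\perp]_J+\big||p|^{1/2}\hat G\big|_J .
\]
By \eqref{P}, we have $|\xi||\zeta|_J\lesssim r$ and
\[
\partial_t\psi+i|\xi|A\psi=O(r),\qquad\partial_t\zeta+i|\xi|E^*E\psi=O(r).
\]
The functional $\mathcal I=|\xi|\re\big(\langle\zeta,i\psi\rangle+\kappa\langle E\psi,iEA\psi\rangle\big)$ therefore satisfies
\[
\mathcal I'+|\xi|^2\big(|E\psi|_J^2+\kappa|EA\psi|_J^2-C\kappa|E\psi|_J|\psi|_J\big)\lesssim r|\xi||\psi|_J+r^2 .
\]
For small $\kappa$, \eqref{SK} yields $\mathcal I'+c|\xi|^2|\psi|_J^2\lesssim r^2$. Also $|\mathcal I|\lesssim|\xi||\hat\phi|_J^2$.

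Multiply by $(1+|\xi|^2)^{N-1}$ and integrate in $\xi$ and $t$. By \eqref{lin}, \eqref{n2} and \eqref{n3},
\[
\int(1+|\xi|^2)^{N-1}r^2d\xi\lesssim\sum_{|\alpha|\le N}\dn{\partial^\alpha\phi^\perp}_J^2+t^{-2}\cE^2+\cE^2\cD^2 .
\]
Lemma \ref{unw} now bounds $\int_1^t\|\partial^\alpha P\phi\|_J^2\,ds$ by $C\cR(t)$ for $1\le|\alpha|\le N$. The same lemma bounds the microscopic part of $\cD_J$.
\end{proof}

\subsection{Spacetime estimate for the metric}

The energy gives only $\cA\lesssim\cE/t$, which is not integrable. Dispersion supplies the missing decay.

\begin{lem}\label{disp}
We have $\int_1^T\cA\,dt\lesssim\sup_{[1,T]}\cE$.
\end{lem}

\begin{proof}
Let $\mathcal J=[t_0,2t_0]\cap[1,T]$ with $t_0\ge1$. By \eqref{lin}, \eqref{n1} and (BA2),
\[
\|\Box k\|_{L^1(\mathcal J;H^{N-1})}\lesssim\sup\cE .
\]
The function $U=(\partial_t+i|\nabla|)k$ solves $(\partial_t-i|\nabla|)U=\Box k$. Apply Lemma \ref{str} to $|\nabla|^{-1}U$, and to $\partial^\alpha U$ for $|\alpha|\le N-2$. Sobolev embedding gives
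\[
\|t\cA\|_{L^4(\mathcal J)}\lesssim\|k\|_{L^4(\mathcal J;L^{12})}+\|\partial k\|_{L^4(\mathcal J;W^{N-2,12})}\lesssim\sup\cE .
\]
By H\"older's inequality, $\int_{\mathcal J}\cA\,dt\lesssim t_0^{-1/4}\sup\cE$. Now sum over dyadic $t_0$.
\end{proof}

\section{Proof of the main theorem}

We first close the weighted estimate, then construct and continue the solution, and finally derive its asymptotics.

\subsection{High-order weighted estimate}

\begin{lem}\label{apriori}
If $\lambda$ is large enough and $\delta$ is then small enough, we have
\begin{equation}\label{ap}
\sup_{[1,T]}\cE+\|\cD\|_{L^2(1,T)}+\int_1^T\cA\,dt\le C_1\varepsilon,
\end{equation}
with $C_1$ independent of $T$.
\end{lem}

\begin{proof}
In \eqref{c1} write $\cL=\nu_0-\cK$, and use \eqref{K} with $\|\phi_\alpha\|_{L^1_p}\lesssim[\phi_\alpha]_J$. Young's inequality gives
\[
\frac d{dt}\|X\|_m^2+2\lambda\cA\big\||p|^{1/2}X\big\|_m^2+\nu_0\dn X_m^2\le C\big(\cD_J^2+\cD_{<l}^2+\cA\cB^2+\cR'\big).
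\]
Multiply by $\kappa^l$ and sum over $\alpha$ and $I$. For a small fixed $\kappa$, the terms $\cD_{<l}^2$ are absorbed on the left. For $\lambda\ge C\kappa^{-N}$, so is $\cA\cB^2$. Lemmas \ref{unw} and \ref{hid} control $W$, $P\phi$ and $\cD_J$. Hence
\[
\cE(t)^2+\int_1^t\cD^2ds\le C\cR(t).
\]
Now use $Cs^{-1}\cE\cD\le\frac14\cD^2+C^2s^{-2}\cE^2$, and take $C\delta\le\frac14$. We obtain
\[
\cE(t)^2+\frac12\int_1^t\cD^2ds\lesssim\varepsilon^2+\int_1^t(\cA+s^{-2})\cE^2ds .
\]
Gronwall's inequality, (BA2) and Lemma \ref{disp} prove \eqref{ap}.
\end{proof}

\subsection{Local existence and continuation}

\begin{lem}\label{loc}
There are $\lambda_0,\delta_*,C_*>0$ with the following property. Take data for \eqref{Bol}, \eqref{wave} at $t_0\ge1$ such that $f\ge0$ and $\cE(t_0)\le\delta_*$, the exponent in the weights being $\theta_0\in[\frac{11}{16},\frac34]$. Let $r_0>0$ and $\lambda_0\cA(t_0)+r_0\le r\le1$, and define the norms with the exponent $\theta_0-r(t-t_0)$.

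Then, for some $d=d(r_0)\in(0,\frac1{16}]$, there is a solution on $[t_0,t_0+d]$ with $f\ge0$, $\sup\cE\le C_*\cE(t_0)$ and $\cD,\cB\in L^2_t$.
\end{lem}

\begin{proof}
Start from $(h^0,f^0)=(0,J)$. Define $k^{j+1}$ by \eqref{wave}, with the coefficients and the right side taken at step $j$. Define $f^{j+1}$ by
\[
\cT^jf^{j+1}=n^j|p|^{-1}\big(Q^+(f^j,f^j)-Q^-(f^{j+1},f^j)\big).
\]
Both linear problems take the given data. The second is solved along characteristics, which never reach $p=0$, and it gives $f^{j+1}\ge0$. It can be written as
\begin{gather*}
\cT^j\phi^{j+1}+\nu_0|p|^{-1}\phi^{j+1}=-\cT^jJ+|p|^{-1}(\cK\phi^j+G_2^j),\\
G_2^j=(n^j-1)(\cK\phi^j-\nu_0\phi^{j+1})+n^j\big(Q^+(\phi^j,\phi^j)-Q^-(\phi^{j+1},\phi^j)\big).
\end{gather*}

Let $E_j,D_j,B_j$ be the norms $\cE,\cD,\cB$ of the $j$th iterate, with $\phi$ in place of $\phi^\perp$ and with factors $\kappa^{|I|}$ as in Lemma \ref{apriori}. Assume inductively that the energies up to step $j$ are $O(\delta_*)$. The wave equation bounds $\partial_t\partial h^j$ in $H^{N-1}$, so $\cA_j\le\cA(t_0)+Cd$. For large $\lambda_0$ and small $d$, the term $rB_{j+1}^2$ therefore absorbs $C\cA_jB_{j+1}^2$.

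The proof of \eqref{n3} bounds the derivatives of $G_2^j$ by $CE_j(D_j+D_{j+1})$. For $\cK Z^I\partial^\alpha\phi^j$ we use \eqref{K}, bounding the $L^1_p$ norm by $E_j$. Terms with fewer Lorentz fields gain a factor $\kappa$ in the sum. The computations of Lemmas \ref{comm} and \ref{unw} now give
\[
\begin{aligned}
E_{j+1}^2(t)+\int_{t_0}^t(D_{j+1}^2+cr_0B_{j+1}^2)\le{}&C\cE(t_0)^2+\Big(\frac14+C\delta_*^2\Big)\int_{t_0}^tD_j^2\\
&+C\int_{t_0}^t(E_j^2+E_{j+1}^2).
\end{aligned}
\]
For small $\delta_*$ and $d$ this closes the induction.

We estimate differences without commuting, using the weight
\[
m=\exp\big((\theta_0-\tfrac1{16}-r(t-t_0))|p|\big).
\]
Put
\[
\Delta_j=\sup_t\big(\|W^{j+1}-W^j\|_{L^2}^2+\|\phi^{j+1}-\phi^j\|_m^2\big)+\int\dn{\phi^{j+1}-\phi^j}_m^2\,dt .
\]
In each product, place the difference in $L^2_x$ and the other factor in $L^\infty_x$, where it is bounded by the norms above. Lemma \ref{bil} and \eqref{K} then give
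\[
\Delta_{j+1}\le\big(\tfrac14+C\delta_*^2+Cd\big)\Delta_j\le\tfrac12\Delta_j .
\]
The iterates converge. By interpolation the limit solves the equations, and by weak compactness it keeps the uniform bounds.
\end{proof}

Fix $\lambda\ge\lambda_0$ and $\delta$ as in Lemma \ref{apriori}, and let $\varepsilon$ be small. Suppose that the solution exists on $[1,t_0]$ and satisfies \eqref{ap}. This holds for $t_0=1$. Apply Lemma \ref{loc} with
\[
\theta_0=\theta(t_0),\qquad r_0=\frac1{64t_0^2},\qquad r=\lambda\cA(t_0)+r_0 .
\]
The function $\cA$ is Lipschitz with constant $O(\varepsilon)$. Hence $-\theta'\ge r$ on an interval $[t_0,t_0+d']$, where $d'$ is bounded below when $t_0$ is bounded. On this interval the weights $m_{\alpha,I}$ are no larger than those of Lemma \ref{loc}.

For small $\varepsilon$, (BA1) and (BA2) therefore hold on $[1,t_0+d']$, and $\cD,\cB$ are square integrable there. Lemma \ref{gauge} gives $\cC=0$, and Lemma \ref{apriori} restores \eqref{ap}. Repeating this step, we obtain a global solution of \eqref{EB} that satisfies \eqref{ap} with $T=\infty$. Since $\theta\ge\frac{11}{16}$, this and \eqref{h} prove \eqref{bound} and the first bound in \eqref{decay}.

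\subsection{Decay and completeness}

\noindent\textbf{Return to equilibrium.}
Let $y(t)=\sum_{1\le|\alpha|\le2}\|\partial^\alpha\phi\|_J^2$, so that $y\lesssim\c D^2$. For these $\alpha$, Lemma \ref{bil} and \eqref{sob} give
\[
\dn{\partial^\alpha Q(\phi,\phi)}_J\lesssim\sqrt y\,\cD .
\]
Pair the differentiated equation \eqref{lin} with $J^{-1}\partial^\alpha\phi$. By \eqref{coer}, \eqref{n2} and \eqref{n3},
\[
y'\lesssim\cD^2y+t^{-1}\cE\cD+t^{-2}\cE^2\cD^2 .
\]
For $t\ge2$, \eqref{ap} provides a time $t_1\in[t/2,t]$ with $y(t_1)\lesssim\varepsilon^2/t$. Gronwall's inequality on $[t_1,t]$ gives $y(t)\lesssim\varepsilon^2t^{-1/2}$. The second bound in \eqref{decay} follows from \eqref{sob}.

\medskip\noindent\textbf{Scattering.}
By \eqref{lin}, \eqref{h} and \eqref{n1},
\[
\|\nabla\Box k\|_{H^{N-2}}\lesssim t^{-1}\cD+(\cA+t^{-2})\cE\in L^1(1,\infty).
\]
Duhamel's formula then produces the free wave $k_\infty$. Lemma \ref{str}, applied on $[1,\infty)$, shows that $\|\partial k\|_{L^\infty}\in L^4(1,\infty)$. This function of $t$ is Lipschitz, so it tends to zero. Therefore $t\|\partial h\|_{L^\infty}\to0$.

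\medskip\noindent\textbf{Geodesic completeness.}
Let $V$ be the tangent of a future-directed causal geodesic of $\tilde g$, with affine parameter $s$. Then $|V^i|\le2V^0$, and the reverse Cauchy--Schwarz inequality gives $0\le g^{00}g(V,V)\le(V^0)^2$. The Christoffel symbols of $\tilde g$ satisfy
\[
\tilde\Gamma^0_{\mu\nu}=\Gamma^0_{\mu\nu}+t^{-1}(2\delta^0_\mu\delta^0_\nu-g^{00}g_{\mu\nu}),\qquad|\Gamma^0_{\mu\nu}|\lesssim\varepsilon/t .
\]
Consequently
\[
\frac{dV^0}{ds}\le-\frac{1-C\varepsilon}t(V^0)^2\le0 .
\]
So the position and the tangent stay bounded on bounded intervals of $s$, and the geodesic extends for all future values of $s$. This proves Theorem \ref{main}. \qed

\end{document}
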